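\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bn}{\mathbf n}
\newcommand{\un}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\gep}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{A reflected random string with a singular drift}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove strong existence and pathwise uniqueness, from every initial condition, for the stochastic heat equation reflected in an arbitrary bounded convex domain $O\subset\R^d$, with a drift in $L^p(O)$, $p\ge2$, $p>d/3$, or more generally in a subcritical Morrey class. The drift need not be monotone or a gradient, and it may be singular up to the boundary. Neither $d/3$ nor the Morrey exponent can be improved. The main tool is a Hardy-type inequality for the Dirichlet form of a Brownian bridge above a convex wall.
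\end{abstract}

\section{Introduction}
Let $O\subset\R^d$ be bounded, open and convex. We study the equation
\begin{equation}\label{1}
\left\{\begin{array}{l}
\partial_tu=\frac12\partial_x^2u+f(u)-\frac12\partial_0\varphi(u)+\bn\,\eta+\dot W,\\[4pt]
u(0,\cdot)=u_0,\quad u(t,0)=a,\quad u(t,1)=b,\\[4pt]
u\in\overline O,\quad\eta\ge0,\quad\eta(\{u\notin\partial O\})=0.
\end{array}\right.
\end{equation}
Here $\dot W$ is an $\R^d$-valued space-time white noise, $\bn$ is an inner normal at $u$, and $\partial_0\varphi$ is the minimal subgradient of a convex function.

Bounebache \cite{B} proved that \eqref{1} is well posed when $f=0$, $\partial O$ is smooth and $\partial_0\varphi\in L^2(O)$. Convexity of the potential is essential there: it gives existence through log-concavity of the invariant measure, and uniqueness through monotonicity. We show that if $d\le5$, square integrability of the drift is enough by itself, in any convex domain. If $d\ge7$ it is not, and the threshold in the Lebesgue scale is $p=d/3$. We keep $\varphi$ in the equation so that our theorem contains the well-posedness theorem of \cite{B} in every dimension.

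Scalar reflected equations go back to \cite{NP,DP}; see also \cite{Z} and the recent papers \cite{GR,LLZ}. Reflected systems with Lipschitz coefficients and spatially regular noise are studied in \cite{Zh,SZ}. Without reflection, scalar equations with irregular drift are treated by comparison in \cite{GP} and by stochastic sewing in \cite{ABLM,BM}; see \cite{ABGS} for equations in Hilbert spaces. The result closest to ours is \cite{DFRV}. It gives pathwise uniqueness, from almost every initial condition, for a bounded measurable drift added to the gradient of a convex potential. That potential must be finite almost everywhere for the Gaussian measure, which excludes reflection.

In finite dimension, the corresponding theory is that of \cite{KR,K} and, with reflection, \cite{C,YZ}. For fractional Brownian motion of index $H$, the threshold for weak existence is $d/p=1/H-1$ \cite{BLM}; see \cite{BLMa} for strong solutions. Our threshold corresponds to $H=1/4$. The critical role of drifts of size $|u|^{-3}$ is familiar from \cite{MP}.

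The vector-valued reflected string has no comparison principle, and near $\partial O$ its law is far from Gaussian. Moreover, the difference of two solutions carries two reflection terms, which obstruct the time averaging used in sewing arguments. We therefore average only in $x$, at fixed time. The resulting bound on $\nabla f(u)$ can be inserted in the energy inequality, where the reflection has a good sign. To obtain it, we prove an inequality for a Dirichlet form, uniformly over convex walls, and transfer it to $u$ by a local coupling. Two ingredients are borrowed. One is the expression of a covariation by forward and backward martingales \cite{FPS}, used for irregular drifts in \cite{Sh}. The other is coupling by change of measure \cite{W}.

Section 2 states the results, and Section 3 solves the equation with a given drift. Sections 4 and 5 contain the main estimates. Well-posedness is proved in Section 6 and sharpness in Section 7.

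\section{Notations and setting}
We choose the origin so that $B(0,r_0)\subset O\subset B(0,R_0)$. An \emph{inner normal} at $y\in\partial O$ is a unit vector $\bn$ with $\bn\cdot(y'-y)\ge0$ for all $y'\in O$. The function $\varphi:\R^d\to[0,+\infty]$ is convex, l.s.c., finite on $O$ and infinite off $\overline O$. The data are $a,b\in\overline O$ and a Borel function $u_0:[0,1]\to\overline O$.

A bounded open set $\Gamma$ is \emph{admissible} if $\varphi$ is Lipschitz on the intersection of $O$ with a neighbourhood of $\overline\Gamma$. This always holds if $\overline\Gamma\subset O$, and it is no restriction if $\varphi=0$ on $\overline O$. For Borel $f$ and $\alpha>0$ we set
\[
[f]_\alpha:=\sup_{y\in\R^d,\ 0<s\le1}s^{\alpha-d/2}\|f\|_{L^2(B(y,s))}.
\]
We write $L=\partial_t-\frac12\partial_x^2$, $D=(0,\infty)\times(0,1)$ and $D_T=(0,T]\times(0,1)$.

\begin{definition}\label{def}
A weak solution of \eqref{1} consists of an $(\mathcal F_t)$-white noise and an adapted pair $(u,\bn\eta)$ such that $u(t)\to u_0$ in $L^2(0,1)$ in probability as $t\downarrow0$, and a.s.
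\begin{itemize}
\item $u\in C((0,\infty)\times[0,1];\overline O)$, with boundary values $a,b$;
\item $\eta$ is a Radon measure on $D$ and, $\eta$-a.e., $u\in\partial O$ and $\bn$ is an inner normal at $u$;
\item $\partial_0\varphi(u)\in L^1_{\rm loc}(D)$ and $f(u)\in L^2_{\rm loc}(D)$;
\item the equation holds in the sense of distributions on $D$.
\end{itemize}
It is strong if it is adapted to the augmented filtration of $W$.
\end{definition}

\begin{theorem}\label{main}
Let $f:\R^d\to\R^d$ be Borel, vanish outside an admissible set, and satisfy $[f]_\alpha<\infty$ for some $\alpha<3$. Then for all data $(u_0,a,b)$, equation \eqref{1} has a strong solution and pathwise uniqueness holds.
\end{theorem}

For $f=0$ this contains \cite[Theorem 2.2]{B}. For $\varphi=0$ it covers, by H\"older's inequality, every
\[
f\in L^p(O;\R^d),\qquad p\ge2,\quad p>d/3.
\]

\begin{theorem}\label{main2}
Let $\varphi=0$ on $\overline O$ and $f(y)=-\lambda y|y|^{-4}\un_{\overline O\setminus\{0\}}(y)$. If $\lambda\ge\lambda_0(O)$, then \eqref{1} has no weak solution for any data, even if one only asks that $f(u)\in L^1_{\rm loc}(D)$.
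\end{theorem}

This drift lies in $L^p$ for all $p<d/3$, and $[f]_3<\infty$ when $d\ge7$. So the condition $\alpha<3$ cannot be relaxed to $\alpha\le3$.

\begin{rem}{\rm
We do not settle the endpoint $f\in L^{d/3}$, which includes $p=2$ in dimension $6$, or the range $d/3<p<2$. Uniqueness is proved in the class $f(u)\in L^2_{\rm loc}(D)$, with no bound required at the boundary of $D$.}
\end{rem}

\subsection{Notations}
We fix $\alpha\in(0,3)$ and put $[f]=[f]_\alpha$ and $\kappa=(3-\alpha)/2$. For $z=(t,x)$ let
\[
Q_r(z)=(t-r^2,t]\times(x-r,x+r),\qquad\rho(z)=\min(\sqrt t,x,1-x).
\]
Let $Q_1=Q_1(0)$ and $Q^*=(-2,0]\times(-3,3)$. The \emph{rescaling} of $u$ at $z_0$ is $\varrho^{-1/2}u(t_0+\varrho^2t,x_0+\varrho x)$, for $\varrho\le1$. It preserves the law of the noise and the space-time $L^2$ norm of the drift. It replaces $f$ by
\begin{equation}\label{scale}
f_\varrho=\varrho^{3/2}f(\varrho^{1/2}\,\cdot),\qquad[f_\varrho]\le\varrho^\kappa[f].
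\end{equation}
We denote by $G$ the Green operator of $L$ on $D$ with zero data, and set $Z=G\dot W$. Recall that in a box of size $r$, the solution of $Lv=h$ with zero data is H\"older continuous and bounded by $Cr^{1/2}\|h\|_{L^2}$.

If $w$ is continuous, $Lw$ is a Radon measure and $j$ is smooth and convex, mollification gives
\begin{equation}\label{kato}
Lj(w)\le\nabla j(w)\cdot Lw,\qquad L|w|^2+|\partial_xw|^2\le2w\cdot Lw.
\end{equation}
In particular $w\cdot Lw\le g|w|$, with $0\le g\in L^1_{\rm loc}$, implies $L|w|\le g$.

\begin{lemma}\label{core}
Let $q$ be continuous on $\overline{Q^*}$ and let $c,B\ge0$. If $q\le B$ on the parabolic boundary and $Lq\le-2B$ on $\{q>c\}$, then $q\le c$ on $Q_1$.
\end{lemma}
\begin{proof}
Given $(t_0,x_0)\in Q_1$, compare $q$ with $c+B(t_0-t+(x-x_0)^2)$ for $t\le t_0$, by the maximum principle.
\end{proof}

\section{The approximating equation}
This section uses penalization, as in \cite{NP,C}.

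\begin{lemma}\label{pen}
Let $U$ be a bounded solution of $L(U-v)=-n(U-p)$ in a rectangle. Let $\bn$ be a unit vector and $c$ a function such that $\bn\cdot p+c\ge0$ inside and $\bn\cdot U+c\ge0$ on the parabolic boundary. Then $\bn\cdot U+c\ge-\delta_n$, where $\delta_n\to0$ depends only on the rectangle and on a modulus of continuity of $c+\bn\cdot v$.
\end{lemma}
\begin{proof}
Take a smooth $\phi$ with $0\le\phi-c-\bn\cdot v\le\sigma$ and $|L\phi|\le C_\sigma$. Then $q=\bn\cdot(U-v)+\phi+C_\sigma/n$ satisfies $(L+n)q\ge0$, and $q\ge0$ on the parabolic boundary. Hence $q\ge0$ and $\bn\cdot U+c\ge-\sigma-C_\sigma/n$.
\end{proof}

Let $\mathcal V$ be the space of continuous functions on $\overline D$ that vanish on $\partial D$.

\begin{prop}\label{det}
For $v\in\mathcal V$ there is a unique function $u=S(v)$ in $C((0,\infty)\times[0,1];\overline O)$ with boundary values $a,b$ and $\liminf_{t\to0}\|u(t)-u_0\|_{L^2}=0$ such that
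\begin{equation}\label{incl}
L(u-v)=-\tfrac12\zeta+\bn\eta,\qquad\zeta\in L^1_{\rm loc}(D),\quad\zeta\in\partial\varphi(u)\ \text{a.e.},
\end{equation}
with $\bn\eta$ as in Definition \ref{def}. The map $S$ is measurable and non-anticipative. If $Gh$ and $G|h|$ belong to $\mathcal V$, then
\begin{equation}\label{lip}
|S(v+Gh)-S(v)|\le G|h|.
\end{equation}
\end{prop}
\begin{proof}
We work on $D_T$. Let $\beta_n(y)=n(y-J_ny)$, with $J_ny\in\overline O$, be the Yosida approximation of $\frac12\partial\varphi$ \cite{Br}. It is monotone and Lipschitz. Both $\beta_n$ and $\partial\varphi$ are bounded by some $M(\sigma)$ at points of $O$ at distance at least $\sigma$ from $\partial O$. Let $u^n$ solve $L(u^n-v)=-\beta_n(u^n)$ with the given data. Lemma \ref{pen}, applied to the supporting half-spaces of $O$, gives $d_n:=\sup\dist(u^n,O)\to0$.

Fix $s\ge0$. Let $H$ be the caloric function with boundary values $a,b$ that starts at time $s$ from the projection of $u^n(s)$ on $\overline O$. It takes values in $\overline O$. Let $v^s$ solve $Lv^s=Lv$ with zero data from time $s$. Given $\sigma\le r_0/2$, we have $|v^s|\le\sigma$ on $[s,s+\tau]$ for small $\tau$, uniformly in $s$. By convexity,
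\[
\hat u=(1-2\sigma/r_0)H+v^s
\]
lies in $O$, at distance at least $\sigma$ from $\partial O$. Monotonicity and \eqref{kato} give $L|u^n-\hat u|\le M(\sigma)$, so
\begin{equation}\label{shrink}
|u^n-H|\le C\sigma+M(\sigma)\tau+d_n\qquad\text{on }[s,s+\tau]\times[0,1].
\end{equation}
Bounded caloric functions with these boundary values are equicontinuous after any positive time. Thus a subsequence of $u^n$ converges to a continuous $u$, uniformly away from $t=0$. The case $s=0$ shows that $u(t)\to u_0$ in $L^2$.

Monotonicity, tested on $B(0,r_0/2)$, gives $\beta_n(u^n)\cdot u^n\ge\frac{r_0}2|\beta_n(u^n)|-C$. Let $\chi\ge0$ be a test function, and let $\tilde u$ be smooth and within $r_0/8$ of $u$ on its support. For large $n$,
\[
\frac{r_0}4\int\chi|\beta_n(u^n)|\le C+\int\chi\tilde u\cdot\beta_n(u^n),
\]
and the equation bounds the right side. So $k=L(u-v)$ is a Radon measure. Passing to the limit in the monotonicity inequality gives $(y-u)\cdot(k+\frac12p\,dz)\ge0$ whenever $p\in\partial\varphi(y)$. Apply this to a countable dense set of pairs $(y,p)$, separately for the absolutely continuous and singular parts of $k$. Maximal monotonicity of $\partial\varphi$ yields \eqref{incl}.

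Any two solutions satisfy $(u-u')\cdot(k-k')\le0$. Uniqueness and \eqref{lip} follow from \eqref{kato} and the maximum principle. In particular the whole sequence $u^n$ converges, so $S$ is measurable and non-anticipative.
\end{proof}

\begin{lemma}\label{null}
Let $u$ be a continuous $\overline O$-valued random field such that $L(u-Z)$ is a Radon measure on $D$. Then a.s.\ the sets $\{u\in\partial O\}$ and $\{u=0\}$ are Lebesgue-null.
\end{lemma}
\begin{proof}
The $x$-derivative of the heat kernel is locally integrable. Hence $\partial_x(u-Z)\in L^1_{\rm loc}$, and $u-Z$ is differentiable in $x$ almost everywhere. Now $Z(t,\cdot)$ is a Brownian bridge plus a smooth function. So at a fixed $(t,x)$, a.s., it has no approximate derivative, and $\delta^{-1/2}(Z(t,x+\delta)-Z(t,x))$ clusters at every point of $\R^d$ as $\delta\downarrow0$. Where $u-Z$ is differentiable, the first fact prevents $x$ from being a density point of $\{u(t,\cdot)=0\}$. The second prevents $u(t,\cdot)$ from staying on one side of a hyperplane through $u(t,x)$. Fubini's theorem concludes.
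\end{proof}

Let $h$ be progressively measurable and a.s.\ in $L^2_{\rm loc}(D)$. A \emph{string with drift $h$} is an adapted continuous $\overline O$-valued field with
\[
Lu=h-\tfrac12\zeta+\bn\eta+\dot W,
\]
where $\zeta$ and $\bn\eta$ are as in \eqref{incl}. By Lemma \ref{null}, $\eta$ is singular, so $\zeta$ has a progressively measurable version.

\section{The Dirichlet form}
Let $e\in\R^d$ satisfy $|e|\le K_0:=2R_0/r_0$. A \emph{wall} is a family of sets
\[
K(x)=\{y:\ \bn_i\cdot y+c_i(x)\ge0\ \text{for all }i\},\qquad x\in[-3,3],
\]
where $|\bn_i|=1$, $\bn_i\cdot e\ge1$, and the functions $c_i\ge1$ are $1$-Lipschitz. The cone $\cC=\{se+y:|y|\le s\}$ satisfies $K(x)+\cC\subset K(x)$. Let $\mu$ be the law of the centred Brownian bridge on $[-3,3]$, and set
\[
\Psi(x,y)=n\dist(y,K(x))^2,\qquad\nu(d\gamma)=e^{-\int\Psi(x,\gamma_x)dx}\mu(d\gamma).
\]

Below, $J$ ranges over the dyadic subintervals of $I=[-1,1]$, and $J^*$ is the concentric interval of length $3|J|$. Fix $m\in C^1(I;\R^d)$ and $f\in C_c^\infty$ with $[f]\le1$. For a path $\gamma$ define
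\begin{gather*}
q_J=\int_J|f(m+\gamma)|^2dx,\qquad A_J=|J|\sup_{x_1,x_2\in J}\Big|\int_{x_1}^{x_2}\nabla f(m+\gamma)\,dx\Big|,\\
\Phi=q_I+\sum_J|J|^{-2}\un_{\{A_J>1\}}.
\end{gather*}
Choose $\ell_0>0$, depending only on $f$, so that $A_J\le1$ and $q_J\le|J|^{1-\alpha}$ whenever $|J|<\ell_0$. Thus $\Phi$ is bounded and l.s.c. Let $\cG$ be the set of paths with $\dist(\gamma_x,K(x))<\ell_0^{1/2}$ for all $x$.

\begin{prop}\label{hardy}
There is $C_0=C_0(d,\alpha,K_0)$ such that, for all cylindrical $F$ of class $C_b^1$,
\[
\int\Phi\un_\cG F^2\,d\nu\le C_0\int\big(F^2+\|\nabla F\|^2_{L^2(-3,3)}\big)\,d\nu.
\]
\end{prop}

All constants in this section depend only on $d,\alpha,K_0$. We write $E$ for expectation under the normalization of $\nu$, and $E_J$ for conditional expectation given the path outside the interior of $J^*$.

\begin{lemma}\label{dom}
Let $|J|\ge\ell_0$, let $\Theta\ge0$ depend only on $\gamma|_J$, and let $B$ be the centred bridge on $J^*$. Then
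\[
E_J[\Theta\un_\cG]\le C\sup_{m_0\ \rm affine}\E\,\Theta(m_0+B).
\]
\end{lemma}
\begin{proof}
Rescale $J$ to $I$; the $c_i$ remain $1$-Lipschitz. We may assume that the values at $\pm3$ are within distance $2$ of the wall, since otherwise $\un_\cG=0$. Their affine interpolation $m_0$ then satisfies $\bn_i\cdot m_0+c_i\ge-8$. So $\psi(x,y)=\Psi(x,m_0(x)+y)$ is convex in $y$, non-increasing along $\cC$, and zero on $8e+\cC$. The conditional law of $B=\gamma-m_0$ is $\hat\nu=\mathcal Z^{-1}e^{-\int\psi}\mu$.

We first show that $\hat\nu(\|B\|_\infty)\le C$. The measure $\hat\nu$ is invariant for $LU=-\frac12\nabla\psi(U)+\dot W$ with zero boundary values \cite{DZ}. Let $U$ be stationary, $v$ the stochastic convolution, and $\sigma=\sup_{t\le T}\|v_t\|_\infty$. Since $\nabla\psi$ vanishes at $v+(8+\sigma)e$, the function $|U-v-(8+\sigma)e|$ is subcaloric. For a large absolute $T$ we get $\|U_T\|_\infty\le C(1+\sigma)+\frac12\|U_0\|_\infty$. Taking expectations proves the claim.

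Let $h_-(y)$ and $k(y)$ be the $\mu$-expectations, given $B_{-1}=y$, of $e^{-\int_{-3}^{-1}\psi}$ and $e^{-\int_{-1}^3\psi}$. Let $h_+(y)$ be that of $e^{-\int_1^3\psi}$ given $B_1=y$. These functions are positive, non-decreasing along $\cC$, and log-concave by Pr\'ekopa's theorem. In particular $|\nabla\log h_-|\le\partial_e\log h_-$. Under $\hat\nu$, the density of $B_{-1}$ is proportional to $h_-k\,e^{-3|y|^2/8}$. Integration by parts gives
\[
\hat\nu\big(|\nabla\log h_-|(B_{-1})\big)\le\hat\nu\big(\partial_e\log(h_-k)(B_{-1})\big)=\tfrac34\hat\nu(e\cdot B_{-1})\le C.
\]
Hence some $y_-$ satisfies $|y_-|+|\nabla\log h_-(y_-)|\le C$. By concavity, $h_-(y)\le Ce^{C|y|}h_-(y_-)$ for all $y$. The same holds for $h_+$ with a point $y_+$.

For a large constant $s$, the ball $B(se,1)$ lies in each of $8e+\cC$ and $y_\pm+\cC$. The bridge stays in this ball throughout $I$ with $\mu$-probability at least $c$. Thus $\mathcal Z\ge c\,h_-(y_-)h_+(y_+)$. On paths restricted to $I$, the density of $\hat\nu$ with respect to $\mu$ is therefore at most $Ce^{C|B_{-1}|+C|B_1|}$. This is bounded by a finite sum of terms $Ce^{\xi\cdot B_{-1}+\xi'\cdot B_1}$. By the Cameron--Martin formula, each term shifts $B|_I$ by an affine function.
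\end{proof}

\begin{lemma}\label{carl}
Put $\Theta_J=|J|^{-2}\un_{\{A_J>1\}\cap\cG}$. For all $J$ and $\delta>0$,
\begin{gather}
E_J\Big[q_J\un_\cG+\sum_{J'\subset J}\Theta_{J'}\Big]\le C|J|^{1-\alpha},\label{c1}\\
E_J\,\un_{\{A_J>1,\ |J|^2q_J\le\delta\}\cap\cG}\le Ce^{-c/\delta}.\label{c2}
\end{gather}
\end{lemma}
\begin{proof}
The case $|J|<\ell_0$ is trivial. Otherwise Lemma \ref{dom} lets us take $\gamma=B$, the bridge on $J^*=[x_-,x_+]$, after changing $m$. Write $g=f(m+B)$. On $J$ the variance of $B_x$ is comparable to $|J|$. Covering $\R^d$ by balls of radius comparable to $|J|^{1/2}$ gives
\begin{equation}\label{gauss}
\E\int_J|g|^2\big(1+|B|^2/|J|\big)\,dx\le C|J|^{1-\alpha}.
\end{equation}
The integral of $\partial_jf^i(m+B)$ is the covariation of $g^i$ and $B^j$, that is, the difference of a backward and a forward It\^o integral. Using the equation of the bridge in both directions, we obtain
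\[
\int_{x_1}^{x_2}\nabla f(m+B)\,dx=(M_{x_2}-M_{x_1})+(\hat M_{x_1}-\hat M_{x_2})+\int_{x_1}^{x_2}Y\,dx.
\]
Here $M$ is a forward and $\hat M$ a backward continuous martingale, with brackets at most $C|g|^2dx$, and $|Y|\le C|g||B|/|J|$.

If $|J|^2q_J\le\delta$, then $|J|\int_J|Y|\le C(\delta/|J|)^{1/2}\|B\|_\infty$. So \eqref{c2} follows from the Gaussian tail of $\|B\|_\infty$ and the exponential martingale inequality.

For \eqref{c1}, put $s_{J'}=|J'|^2q_{J'}$. Stop each martingale on $J'$ when the integral of $|g|^2$ reaches $|J'|^{-2}$, and use its fourth moment. Use the Cauchy--Schwarz inequality for $Y$. This gives
\[
\bbP(A_{J'}>1)\le C\,\E(1\wedge s_{J'})^2+C|J'|^3\,\E\int_{J'}|Y|^2.
\]
Multiply by $|J'|^{-2}$ and sum over $J'\subset J$. The result is at most
\[
C\,\E\int_J|g(x)|^2\sum_{J'\ni x}\min(s_{J'},s_{J'}^{-1})\,dx+C|J|\,\E\int_J|Y|^2.
\]
From an interval to its child, $s_{J'}$ decreases by a factor of at least $4$. So the inner sum is at most $8/3$, and \eqref{gauss} concludes.
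\end{proof}

\begin{proof}[Proof of Proposition \ref{hardy}]
Write $F_J=E_JF$ and $\cE_J=E\|\nabla F\|^2_{L^2(J^*)}$. The conditional law on $J^*$ has a log-concave density with respect to a Gaussian measure whose covariance is at most $C|J|^2$. By the Bakry--\'Emery criterion \cite{BGL} and finite-dimensional approximation,
\begin{equation}\label{lsi}
E_J(F-F_J)^2+{\rm Ent}_J\big((F-F_J)^2\big)\le C|J|^2E_J\|\nabla F\|_{L^2(J^*)}^2.
\end{equation}

Let $(\theta_J)_{J\subset J_0}$ be non-negative random variables, finitely many of them non-zero, with $E_J\sum_{J'\subset J}\theta_{J'}\le C|J|^{1-\alpha}$ for all $J\subset J_0$. We claim that
\begin{equation}\label{chain}
\sum_{J\subset J_0}E\,\theta_J(F_J-F_{J_0})^2\le C|J_0|^{2\kappa}\cE_{J_0}.
\end{equation}
Telescope $F_J-F_{J_0}$ along the ancestors of $J$. If $\hat J$ is the parent of $J$, then $J^*\subset\hat J^*$. So $F_J-F_{\hat J}$ depends only on the path outside $J^*$, and its second moment is at most $C|J|^2\cE_{\hat J}$. By Minkowski's inequality, the square root of the left side of \eqref{chain} is at most
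\[
\sum_{k\ge1}\Big(\sum_{|J|=2^{-k}|J_0|}E\Big[(F_J-F_{\hat J})^2\sum_{J'\subset J}\theta_{J'}\Big]\Big)^{1/2}
\le C\sum_{k\ge1}(2^{-k}|J_0|)^\kappa\cE_{J_0}^{1/2}.
\]
This proves the claim.

Apply \eqref{chain} with $\theta_J=q_J\un_\cG$ on a single generation and zero elsewhere. Since $f$ is bounded, \eqref{lsi} shows that the sum of $E\,q_J(F-F_J)^2$ over this generation tends to $0$ as the generation becomes finer. Therefore, for every $J$,
\begin{equation}\label{hq}
E\,q_J\un_\cG(F-F_J)^2\le C|J|^{2\kappa}\cE_J.
\end{equation}
Let $\mathcal B_J$ be the event in \eqref{c2} with $\delta=|J|^\kappa$. Then
\[
\Theta_J\le|J|^{-\kappa}q_J\un_\cG+|J|^{-2}\un_{\mathcal B_J}.
\]
By \eqref{c2}, $E_J\exp(c|J|^{-\kappa}\un_{\mathcal B_J})\le C$. The entropy inequality and \eqref{lsi} give $E\,\un_{\mathcal B_J}(F-F_J)^2\le C|J|^{2+\kappa}\cE_J$. Together with \eqref{hq}, this yields
\[
\sum_JE\,\Theta_J(F-F_J)^2\le C\sum_J|J|^\kappa\cE_J\le C\cE_I.
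\]
Adding \eqref{chain} for $\theta=\Theta$ and \eqref{hq} for $J=I$, we get $E\,\Phi\un_\cG(F-F_I)^2\le C\cE_I$. Finally $F_I=EF$, and $E\,\Phi\un_\cG\le C$ by \eqref{c1}.
\end{proof}

\section{A local estimate}
For a box $Q=(t_1,t_2]\times I_Q$ and a matrix field $V$, let
\begin{gather*}
\|w\|_Q^2=\sup_t\|w(t)\|^2_{L^2(I_Q)}+\|\partial_xw\|_{L^2(Q)}^2,\\
N_Q(V)=\sup_{\|w_1\|_Q,\|w_2\|_Q\le1}\int_{t_1}^{t_2}\sup_{x_1,x_2\in I_Q}\Big|\int_{x_1}^{x_2}w_1\cdot Vw_2\,dx\Big|\,dt,\\
\Xi_Q(f,u)=\|f(u)\|_{L^2(Q)}+N_Q(\nabla f(u)).
\end{gather*}
The quantity $\Xi_Q$ is invariant under rescaling, homogeneous in $f$, and subadditive when $Q$ is covered by sub-boxes.

\subsection{A receding wall}
We now let the $c_i$ depend on $t\in[-2,0]$, with $0\le\partial_tc_i\le1+K_0$, and we let $m$ be smooth on $\overline{Q^*}$. Both are deterministic.

\begin{lemma}\label{model}
Let $X$ be adapted and continuous on $\overline{Q^*}$, let $g$ be progressively measurable, and let $\Lambda\ge2$. Suppose that on an event $\Omega_0$
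\[
|X|\le\Lambda,\quad\|g\|_{L^2(Q^*)}\le\Lambda,\quad X\in K,\quad LX=g+\bn\eta+\dot W,
\]
where, $\eta$-a.e., $\bn\cdot e\ge1$ and $\bn$ is an inner normal to $K$ at $X$. Then for $f\in C_c^\infty$ and some $C=C(d,\alpha,K_0)$,
\[
\bbP\big(\Omega_0\cap\{\Xi_{Q_1}(f,m+X)>C\Lambda^2[f]\}\big)\le e^{-\Lambda^2}.
\]
\end{lemma}
\begin{proof}
Assume $[f]=1$, and give the objects of Section 4 a subscript $t$.

\emph{Step 1: reduction to $\Phi$.} Fix $t$ and let $V=\nabla f(m+X)$. Let $\ell$ be the largest dyadic length such that $A_J\le1$ for all $J$ of length $\ell$. Then $\ell^{-2}\le1+4\Phi_t(X_t)$. Integration by parts on each such $J$ gives, for matrix-valued $\phi$,
\[
\Big|\int_{x_1}^{x_2}V:\phi\,dx\Big|\le\ell^{-2}\|\phi\|_{L^1(I)}+2\ell^{-1}\|\partial_x\phi\|_{L^1(I)}.
\]
Taking $\phi=w_1\otimes w_2$ and integrating in time, we get
\begin{equation}\label{form}
\Xi_{Q_1}(f,m+X)\le C\Big(1+\int_{-1}^0\Phi_t(X_t)\,dt\Big).
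\end{equation}

\emph{Step 2: a reference process.} Let $\bar U$ solve $L\bar U=-\frac12\nabla\Psi_t(\bar U)+\dot W$ in $Q^*$ with zero lateral values. Start it from an independent bridge conditioned to be bounded by $1$. Since $c_i\ge1$, this initial law is at most $C\nu_{-2}$. Put $P_t=\Phi_t\un_{\cG_t}/(2C_0)$. We claim that
\begin{equation}\label{fk}
\E\exp\int_{-2}^0P_t(\bar U_t)\,dt\le C.
\end{equation}
With coefficients frozen at time $t$, the process is associated with the closure of the form $\frac12\int\|\nabla F\|^2d\nu_t$ \cite{DZ}. By Proposition \ref{hardy}, its Feynman--Kac operator over a time $\tau$ has norm at most $e^{\tau/2}$ on $L^2(\nu_t)$. The wall recedes, so $\nu_s\le\nu_t\le\mu$ for $s\le t$. These bounds can therefore be composed, which proves \eqref{fk} for coefficients frozen along a partition of $[-2,0]$. As the mesh tends to $0$, the solutions converge uniformly. Since $P$ is jointly l.s.c., Fatou's lemma gives \eqref{fk}.

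\emph{Step 3: coupling.} Switch $g$ off when its $L^2$ norm would exceed $\Lambda$; this changes nothing on $\Omega_0$. Let $j(w)=(\delta^2+|w|^2)^{1/2}$ with $\delta$ small. Let $U$ have the same data as $\bar U$ and solve
\[
LU=-\tfrac12\nabla\Psi_t(U)+g-6\Lambda\nabla j(U-X)+\dot W.
\]
The added drift has $L^2$ norm at most $C\Lambda$. Girsanov's theorem, the Cauchy--Schwarz inequality and \eqref{fk} give
\begin{equation}\label{gir}
\E\exp\Big(\frac12\int_{-2}^0P_t(U_t)\,dt\Big)\le Ce^{C\Lambda^2}.
\end{equation}
By Lemma \ref{pen}, a.s.\ $U+\delta_ne\in K$ with $\delta_n\to0$. Thus $d_n:=\sup\dist(U,K)\to0$. On $\Omega_0$, the difference $w=U-X$ satisfies
\[
Lj(w)\le-6\Lambda|w|^2/j(w)^2+\delta^{-1}d_n\eta,
\]
by \eqref{kato} and the convexity of $K$. Moreover $\eta\le L\psi$, where $\psi=e\cdot(X-v)$ and $v$ solves $Lv=g+\dot W$ with zero data. The function $\psi$ is continuous and does not depend on $n$.

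For large $n$, the function $q=j(w)-\delta^{-1}d_n\psi$ is within $\delta$ of $j(w)$. Hence $Lq\le-4\Lambda$ on $\{q>3\delta\}$, and $q\le2\Lambda$ on the parabolic boundary. Lemma \ref{core} gives $|U-X|\le4\delta$ on $Q_1$. Also $U_t\in\cG_t$ for all $t$ once $n$ is large. Let $n\to\infty$ and then $\delta\to0$ in \eqref{gir}. By Fatou's lemma,
\[
\E\Big[\un_{\Omega_0}\exp\Big(\frac1{4C_0}\int_{-1}^0\Phi_t(X_t)\,dt\Big)\Big]\le Ce^{C\Lambda^2}.
\]
Markov's inequality and \eqref{form} conclude.
\end{proof}

\subsection{The estimate for the string}
We fix an admissible set $\Gamma$.

\begin{prop}\label{local}
There are $r_1>0$ and constants $C_k$, depending only on $O,\varphi,\Gamma,\alpha$ and $k\ge1$, with the following property. If $u$ is a string with drift $h$, $r\le r_1$, $\overline{Q_{2r}(z)}\subset D$ and $f\in C_c^\infty(\Gamma)$, then
\[
\E\big[\Xi_{Q_r(z)}(f,u)^k;\ \|h\|_{L^2(Q_{2r}(z))}\le1\big]\le C_k\big([f]r^{\kappa/2}\big)^k.
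\]
The same bound holds for $\|f(u)\|_{L^2(Q_r(z))}$ if $f$ is Borel and vanishes off $\Gamma$.
\end{prop}
\begin{proof}
Set
\[
\gep=\kappa/60,\qquad\sigma=r^{1/2-\gep},\qquad R=r^{1+\gep},\qquad\varrho=r^{1+6\gep}.
\]
Let $v$ solve $Lv=h+\dot W$ in $Q_{2r}(z)$ with zero data. Let $\Omega_1$ be the event that $\|h\|_{L^2(Q_{2r}(z))}\le1$ and $|v|\le\sigma$. By Gaussian concentration, the second condition removes probability at most $C\exp(-cr^{-2\gep})$. We work on $\Omega_1$ and fix a box $Q_\varrho(z_1)\subset Q_r(z)$.

\emph{Step 1: comparison with a caloric function.} Let $\bar H$ be the caloric function in $Q_{2r}(z)$ with the boundary values of $u$. The proof of \eqref{shrink} gives $|u-\bar H|\le C\sigma_0+4M(\sigma_0)r^2$ for any $\sigma_0\in[\sigma,r_0/2]$. By interior regularity of $\bar H$, the oscillation of $u$ on $Q_{c_1r}(z_1)$ is below any prescribed constant, provided $c_1$ and $r_1$ are small. If $u(Q_\varrho(z_1))$ misses $\Gamma$, then $\Xi_{Q_\varrho(z_1)}=0$. Let $\Omega_0$ be the remaining part of $\Omega_1$. There, admissibility and Lemma \ref{null} give $|\zeta|\le C$ a.e.\ on $Q_{c_1r}(z_1)$.

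Put $s=t_1-R^2$. Extend $u(s,\cdot)$ by zero to $\R$, and let $H$ be its heat extension for $t>s$. It takes values in $\overline O$. In $Q_{c_1r}(z_1)\cap\{t>s\}$, let $v^s$ solve $Lv^s=h-\frac12\zeta+\dot W$ with zero data. On $\Omega_0$ we have $|v^s|\le3\sigma$. So $\hat u=(1-3\sigma/r_0)H+v^s$ lies in $\overline O$, and $|u-\hat u|$ is subcaloric. It is at most $C\sigma$ at time $s$. On $Q_{3\varrho}(z_1)$ its lateral values contribute at most $C\exp(-cr^{-2\gep})$. Hence, for a suitable $C_1$,
\begin{equation}\label{close}
|u-H|\le\Sigma:=C_1\sigma\qquad\text{on }Q_{3\varrho}(z_1).
\end{equation}

\emph{Step 2: the wall.} Let $y_1=H(z_1)$ and $e=-2y_1/r_0$. Consider all functions $l_i(y)=\bn_i\cdot(y-y_i')$, where $y_i'\in\partial O$, $|y_i'-y_1|\le r_0/2$ and $\bn_i$ is an inner normal at $y_i'$. Since $l_i(0)\ge r_0$, we have $\bn_i\cdot e\ge1$.

The function $l_i(H)$ is the heat extension of a function with values in $[0,2R_0]$. Differentiating the Gaussian kernel and using H\"older's inequality, we get on $Q_{3\varrho}(z_1)$
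\[
R|\partial_xl_i(H)|+R^2|\partial_tl_i(H)|\le C\,l_i(H)^{1-\gep}.
\]
Pass to the rescaled coordinates at $z_1$. The Lipschitz constants in $t$ and $x$ of $\varrho^{-1/2}(l_i(H)\wedge\Sigma)$ on $Q^*$ are at most
$C\varrho^{1/2}\Sigma^{1-\gep}/R\le Cr^{\gep/2}\le1$. Therefore
\[
c_i=\varrho^{-1/2}(l_i(H)\wedge\Sigma)+(t+3)\,\bn_i\cdot e
\]
defines a receding wall. Put
\[
m=\varrho^{-1/2}H+(t+3)e,\quad X=\varrho^{-1/2}u-m,\quad g=\varrho^{3/2}(h-\tfrac12\zeta)-e.
\]
On $\Omega_0$, \eqref{close} shows that $X\in K$. The oscillation of $H$ on $Q_{3\varrho}(z_1)$ is at most $C\varrho/R$, so $|u-y_1|\le r_0/2$ there. Thus, $\eta$-a.e., $\bn=\bn_i$ for some $i$ with $l_i(u)=0$. For this $i$ we have $l_i(H)\le\Sigma$, whence $\bn_i\cdot X+c_i=0$. The hypotheses of Lemma \ref{model} thus hold with $\Lambda=Cr^{-4\gep}$.

\emph{Step 3: conclusion.} The wall and $m$ are functions of $u(s,\cdot)$, so we may apply Lemma \ref{model} conditionally on $u(s,\cdot)$. Cover $Q_r(z)$ by $Cr^{-18\gep}$ sub-boxes of size $\varrho$ and use \eqref{scale}. For small $r$ we obtain
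\[
\Xi_{Q_r(z)}\le C[f]r^{\kappa-26\gep}\le[f]r^{\kappa/2}
\]
on $\{\|h\|_{L^2(Q_{2r}(z))}\le1\}$, outside an event of probability $\exp(-r^{-\gep})$. Now apply this to $C8^j$ sub-boxes of size $2^{-j}r$. We get $\Xi_{Q_r(z)}\le C8^j[f]r^{\kappa/2}$, outside an event of probability $C8^j\exp(-2^{j\gep})$. This gives all moments.

The $L^2$ bound passes to l.s.c.\ $|f|$ by monotone convergence. A bounded Borel $|f|$ has uniformly bounded l.s.c.\ majorants that vanish off $\Gamma$ and converge to it in $L^2$, hence in $[\,\cdot\,]$. Truncation gives the general case.
\end{proof}

Apply the proposition to the indicator of a null set relatively compact in $O$, and use Lemma \ref{null}. We see that a string a.s.\ avoids any given null subset of $\overline O$ at almost every $(t,x)$. Since $\varphi$ is differentiable a.e.\ in $O$, every string satisfies
\begin{equation}\label{minimal}
\zeta=\partial_0\varphi(u)\quad\text{a.e.}
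\end{equation}

\section{Pathwise uniqueness and strong solutions}
\subsection{A priori bounds}
Fix an integer $T$ and a small $r_*>0$, and let $\bar\rho=\rho\wedge r_*$. Let $\cW$ be a Whitney partition of $D_T$, up to a null set, into dyadic boxes $Q=Q_{r_Q}(z_Q)$ with $c\bar\rho(z_Q)\le r_Q\le\bar\rho(z_Q)/200$. The boxes $2Q=Q_{2r_Q}(z_Q)$ have bounded overlap, uniformly in $r_*$. We call $h$ \emph{tame} if $\|h\|_{L^2(2Q)}\le1$ for all $Q\in\cW$.

\begin{lemma}\label{tame}
Let $u$ be a string with drift $h=f(u)$, where $f$ vanishes off $\Gamma$ and $[f]\le M$. Then $h$ is tame with probability at least $1-C_{M,T}\,r_*$.
\end{lemma}
\begin{proof}
Call $Q_r(z)$ a lattice box if $r\le r_*$ is dyadic, $z\in r^2\mathbb Z\times r\mathbb Z$, $t\le T+1$ and $\overline{Q_{2r}(z)}\subset D$. There are $O(r^{-3})$ of each size. By Proposition \ref{local} with $k$ large, with probability at least $1-Cr_*$ all of them satisfy
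\begin{equation}\label{impl}
\|h\|_{L^2(Q_{2r}(z))}\le1\ \Longrightarrow\ \|h\|_{L^2(Q_r(z))}\le r^{\kappa/4}.
\end{equation}
On this event, suppose that a lattice box with $\rho(z)\ge20r$ has $\|h\|_{L^2(Q_{2r}(z))}>1$. Then $\|h\|_{L^2(Q_{r/2}(z'))}\ge c$ for some lattice box with $z'\in\overline{Q_{2r}(z)}$, where $c$ is absolute. For small $r_*$, \eqref{impl} forces $\|h\|_{L^2(Q_r(z'))}>1$. Iterating, we find arbitrarily small boxes inside $Q_{10r}(z)$ on which $h$ has norm larger than $1$. This contradicts $h\in L^2_{\rm loc}(D)$. Every $2Q$ lies in some $Q_{2r}(z)$ of this kind, so $h$ is tame.
\end{proof}

\begin{lemma}\label{green}
If $h$ is tame, then $Gh$ and $G|h|$ are continuous on $\overline{D_T}$, and $G|h|\le C_{r_*,T}\,\rho^{1/2}$. If the $h_k$ are tame and tend to $0$ in each $L^2(Q)$, then $G|h_k|\to0$ uniformly on $D_T$.
\end{lemma}
\begin{proof}
We bound $\sum_Q\|G(z,\cdot)\|_{L^2(Q)}$. The boundedly many boxes near $z$ contribute $C\rho(z)^{1/2}$. For the others, interior estimates bound the term by $Cr_Q^{-3/2}$ times the integral of $G(z,\cdot)$ over a neighbourhood of $Q$ of comparable size. So they contribute at most $CG(\rho^{-3/2})(z)$. With $\hat x=x\wedge(1-x)$, the Dirichlet heat kernel at time $s$ is at most
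\[
C\big(1\wedge\hat x/\sqrt s\big)\big(1\wedge\hat y/\sqrt s\big)s^{-1/2}e^{-(x-y)^2/Cs}.
\]
It follows that
\[
G(\rho^{-3/2})(z)\le C\int_0^t\big(1\wedge\hat x/\sqrt s\big)\big(s^{-3/4}+(t-s)^{-3/4}\big)\,ds\le C\rho(z)^{1/2}.
\]
For small $\delta$, the contribution to $G|h|$ of the boxes with $r_Q<\delta$ is caloric on $\{\rho>C\delta\}$. It is therefore at most $C\delta^{1/2}$ everywhere. Only finitely many boxes remain, and the other assertions follow.
\end{proof}

\subsection{An energy inequality}
The weight
\[
\omega=e^{-t/r_*^2}\,t^{-1/4}(x(1-x))^{1/2}
\]
is comparable on $2Q$ to $\omega_Q=\omega(z_Q)$. It satisfies
\begin{equation}\label{weight}
-(\partial_t+\tfrac12\partial_x^2)\omega\ge c\,\omega\bar\rho^{-2},\qquad\sum_Q\omega_Qr_Q^2\le C\int_{D_T}\omega\bar\rho^{-1}<\infty.
\end{equation}
Let $\|h\|_{Q,*}=\sup\{\int_Qh\cdot w:\|w\|_Q\le1\}$. Then
\[
\|h\|_{Q,*}\le r_Q\|h\|_{L^2(Q)},\qquad\|Vw\|_{Q,*}\le N_Q(V)\|w\|_Q.
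\]
We set $\|w\|_\cX^2=\sum_Q\omega_Q\|w\|_Q^2$ and $\|h\|_\cY^2=\sum_Q\omega_Q\|h\|_{Q,*}^2$. The latter is finite if $h$ is tame.

\begin{lemma}\label{energy}
Let $v\in\mathcal V$, let $h$ be a multiple of a tame function, and let $w=S(v+Gh)-S(v)$. Then $\|w\|_\cX\le C\|h\|_\cY$, with $C$ independent of $r_*$.
\end{lemma}
\begin{proof}
By \eqref{kato} and monotonicity, $L|w|^2+|\partial_xw|^2\le2w\cdot h$. Test this, up to an arbitrary time, with a cutoff that equals $1$ on $Q$ and vanishes near the parabolic boundary of $2Q$. We get
\begin{equation}\label{cacc}
\|w\|_Q^2\le C\int_{2Q}\bar\rho^{-2}|w|^2+C\sum_{Q'\cap2Q\ne\emptyset}\|w\|_{Q'}\|h\|_{Q',*}.
\end{equation}
The last sum may also be replaced by $\int_{2Q}|w||h|$. By \eqref{lip} and Lemma \ref{green}, $|w|=O(\rho^{1/2})$. So $\|w\|_Q^2=O(r_Q^2)$, and both $\|w\|_\cX$ and $\int\omega\bar\rho^{-2}|w|^2$ are finite by \eqref{weight}.

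We may therefore test with $\omega$: the errors from cutting off near $\partial D$ are tails of this last integral. We obtain
\[
c\int_{D_T}\omega\bar\rho^{-2}|w|^2\le2\int_{D_T}\omega\,w\cdot h\le C\|w\|_\cX\|h\|_\cY.
\]
Multiplying \eqref{cacc} by $\omega_Q$ and summing gives $\|w\|_\cX^2\le C\|w\|_\cX\|h\|_\cY$.
\end{proof}

\subsection{Stability}
\begin{prop}\label{stab}
Let $f$ vanish off $\Gamma$, let $g\in C_c^\infty(\Gamma)$, and assume $[f],[g]\le M$. Let $u^0,u^1$ solve \eqref{1} with drifts $f,g$ respectively, and with the same data and noise. Then $\E\|u^1-u^0\|^2_{L^2(D_T)}\to0$ as $[f-g]\to0$, uniformly over all such pairs.
\end{prop}
\begin{proof}
Let $h^0=f(u^0)$, $h^1=g(u^1)$ and $h=h^1-h^0$. By Lemmas \ref{tame} and \ref{green}, $Gh^i\in\mathcal V$ a.s., so $u^i=S(Z+Gh^i)$. For $\theta\in[0,1]$,
\[
u^\theta=S(Z+Gh^0+\theta Gh)
\]
is a string with drift $h^0+\theta h$. Let $\Omega_*$ be the event that $h^0$ and $h^1$ are tame. On $\Omega_*$ all these drifts are tame. Put
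\[
Y_Q=\int_0^1N_Q(\nabla g(u^\theta))^2\,d\theta.
\]
For $k\ge4/\kappa$, Jensen's inequality and Proposition \ref{local} give
\begin{equation}\label{small}
\E\big[\sup_QY_Q^k;\Omega_*\big]\le C\sum_Qr_Q^4\le Cr_*.
\end{equation}

On $\Omega_*$, let $w_i=u^{(i+1)/n}-u^{i/n}$. By \eqref{lip} and Lemma \ref{energy}, $\sup|w_i|=O(1/n)$ and $\|w_i\|_\cX\le C\|h\|_\cY/n$. Taylor's formula gives
\[
g(u^1)-g(u^0)=\sum_{i<n}\nabla g(u^{i/n})w_i+O(1/n).
\]
The integrand of $Y_Q$ is continuous in $\theta$. So the Cauchy--Schwarz inequality yields
\[
\|g(u^1)-g(u^0)\|_{Q,*}^2\le Y_Q\liminf_n\,n\sum_{i<n}\|w_i\|_Q^2.
\]
By Fatou's lemma, $\|g(u^1)-g(u^0)\|_\cY^2\le C\sup_QY_Q\,\|h\|_\cY^2$.

By \eqref{small} and Lemma \ref{tame}, the factor $C\sup_QY_Q$ is at most $1/4$ on an event $\Omega'\subset\Omega_*$ of probability at least $1-Cr_*$. Since $h=g(u^1)-g(u^0)+(g-f)(u^0)$, on $\Omega'$ we have
\[
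\|u^1-u^0\|_\cX\le C\|h\|_\cY\le2C\|(g-f)(u^0)\|_\cY.
\]
Proposition \ref{local} and \eqref{weight} now give $\E[\|u^1-u^0\|_\cX^2;\Omega']\le C_{r_*}[f-g]^2$. Both solutions are bounded, so it suffices to let $[f-g]\to0$ and then $r_*\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $f_k$ be mollifications of $f$. Enlarging $\Gamma$ slightly, we have $f_k\in C_c^\infty(\Gamma)$. Increasing $\alpha$ slightly, we also have $[f_k-f]\to0$: small balls are controlled by the original exponent, and the others by convergence in $L^2$. By \eqref{lip}, Picard iteration solves $u^k=S(Z+Gf_k(u^k))$. By \eqref{minimal}, $u^k$ is a strong solution with drift $f_k$.

Proposition \ref{stab} shows that any weak solution with drift $f$ is the limit of the $u^k$ built from its noise. This gives pathwise uniqueness of $u$, and the equation then determines $\bn\eta$.

The same proposition shows that $(u^k)$ is Cauchy in $L^2(\Omega\times D_T)$. For $h^k=f_k(u^k)$, write
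\[
h^k-h^l=(f_k-f_j)(u^k)+\big(f_j(u^k)-f_j(u^l)\big)+(f_j-f_l)(u^l).
\]
By Proposition \ref{local} and Lemma \ref{tame}, the outer terms are small in $L^2_{\rm loc}$, in probability, when $j,k,l$ are large. The middle term tends to $0$ for fixed $j$. So $h^k$ converges in $L^2_{\rm loc}$, in probability, to a progressively measurable $h$. The limit is again tame with probability at least $1-Cr_*$.

Set $u=S(Z+Gh)$. By Lemma \ref{green} and \eqref{lip}, $u^k\to u$ uniformly on $D_T$, in probability. Proposition \ref{local} applies to the string $u$. The decomposition above, with $(f,u)$ in place of $(f_l,u^l)$, then shows that $h=f(u)$. By \eqref{minimal}, $u$ is a strong solution.
\end{proof}

\section{The critical drift}
We prove Theorem \ref{main2}. Attracting singularities give the supercritical counterexamples of \cite{BLM}. Here the drift is invariant under rescaling, and we use a branching argument.

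For a box $Q$ of size $r$, let $Q^*\supset Q$ be the corresponding copy of the rectangle of Lemma \ref{core}. Let $v_Q$ solve $Lv_Q=\dot W$ in $Q^*$ with zero data. Call $Q$ \emph{good} if $|v_Q|\le K_1r^{1/2}$, where $K_1=K_1(d)$ makes the probability of this event at least $15/16$. The \emph{children} of $Q$ are the $36$ boxes of size $r/6$ whose starred rectangles tile $Q$. Fix a root box of size $r_2$, with $K_1r_2^{1/2}\le r_0$, whose starred rectangle has closure in $D$. Let $K_2=\max(4K_1,R_0r_2^{-1/2})$.

Call a box $0$-fertile if it is good. Call it $(k+1)$-fertile if it is good and at least $18$ of its children are $k$-fertile. These events depend only on the noise in $Q^*$, so they are independent among siblings. The probabilities $p_k$ of failure thus satisfy
\[
p_{k+1}\le\tfrac1{16}+2^{36}p_k^{19},
\]
and $p_k\le1/8$ by induction. Hence, with probability at least $7/8$, every generation $k$ contains at least $18^k$ boxes which are good together with all their ancestors.

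Suppose that $u$ is a solution with $f(u)\in L^1_{\rm loc}(D)$, and that $\lambda\ge32(3K_2)^4$. We claim that $|u|\le K_2r^{1/2}$ on each of these boxes, where $r$ is its size. This holds for the root. Assume that it holds for the parent of a good box, and rescale that box to $Q_1$. On $Q^*$ we then have $|u|\le3K_2$ and $|v_Q|\le K_2/4$. So $w=u-v_Q$ satisfies $|w|\le4K_2$.

Since $v_Q$ takes values in the rescaled $\overline O$, we have $w\cdot\bn\le0$, $\eta$-a.e. On $\{|w|>K_2/2\}$ we have $w\cdot u\ge K_2|w|/4$. By \eqref{kato}, on this set,
\[
L|w|\le-\lambda\frac{K_2/4}{(3K_2)^4}\le-8K_2.
\]
Lemma \ref{core} gives $|w|\le K_2/2$ on $Q_1$, which proves the claim.

By Lemma \ref{null}, $u\ne0$ almost everywhere. So the integral of $|f(u)|$ over each of these boxes is at least $\lambda K_2^{-3}r^{3/2}$. Its integral over the root is therefore at least $c\,(18\cdot6^{-3/2})^k$ for every $k$. Since $18>6^{3/2}$, this contradicts local integrability and proves Theorem \ref{main2}. \qed

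\end{document}
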